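\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}
\numberwithin{equation}{section}

\def\bC{\mathbb{C}}
\def\bQ{\mathbb{Q}}
\def\bZ{\mathbb{Z}}
\def\bF{\mathbb{F}}
\def\G{\mathbf{G}}
\def\M{\mathbf{M}}
\def\N{\mathbf{N}}
\def\T{\mathbf{T}}
\def\GL{\mathbf{GL}}
\def\cG{\mathcal{G}}
\def\cI{\mathcal{I}}
\def\cO{\mathcal{O}}
\def\cS{\mathcal{S}}
\def\cV{\mathcal{V}}
\def\cW{\mathcal{W}}
\def\fg{\mathfrak{g}}
\def\fh{\mathfrak{h}}
\def\fl{\mathfrak{l}}
\def\fm{\mathfrak{m}}
\def\fn{\mathfrak{n}}
\def\fp{\mathfrak{p}}
\def\an{\mathrm{an}}
\def\ab{\mathrm{ab}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
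\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\trdeg}{trdeg}
\newcommand{\step}[1]{\vskip1em\noindent\emph{Step #1.}}

\title{Linear Shafarevich morphisms are period maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for any collection of complex local systems on a smooth quasiprojective variety there is an admissible real variation of mixed Hodge structures whose period map is constant on an analytic germ exactly when the local systems are isotrivial on the Zariski closure of that germ. Hence every proper linear Shafarevich morphism of a smooth variety is the Stein factorization of a period map, and a smooth variety has a large local system if and only if it has a period map with discrete fibers.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
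\tableofcontents

\section{Introduction}

Shafarevich's question on the holomorphic convexity of universal covers led Campana \cite{Cam} and Koll\'ar \cite{Kol} to look for a map contracting precisely those subvarieties of a variety $X$ whose fundamental groups have finite image in a given quotient of $\pi_1(X)$. The question has recently been answered in the negative for general fundamental groups \cite{OAI1,OAI2}, but for linear ones the answer is positive, and Hodge theory supplies the model example. If a local system underlies an integral variation of Hodge structures, its period map contracts exactly the subvarieties on which the monodromy is finite. See \cite{GGK} for this point of view.

Most local systems underlie no variation. Nonetheless they all have Shafarevich morphisms. This is due to Eyssidieux \cite{Eys} and Eyssidieux--Katzarkov--Pantev--Ramachandran \cite{EKPR} for the maximal linear quotients in the projective case, and to Bakker--Brunebarbe--Tsimerman \cite{BBT} in general, following work of Brunebarbe \cite{Bru} and Deng--Yamanoi \cite{DY}. These constructions combine period maps with a second, non-archimedean ingredient, the Katzarkov--Zuo reduction obtained from harmonic maps to Bruhat--Tits buildings. There are three apparent reasons why period maps alone should not be enough. A local system with infinite monodromy may deform to a variation with constant period map. The fibers of a period map with nondiscrete monodromy can be Zariski dense. Finally, a local system might be unitary under every complex embedding of its coefficients and unbounded at a finite place.

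Our first main result is that period maps are enough after all.

\begin{thm}\label{main baby}
Let $X$ be a smooth quasiprojective variety and $\Sigma$ a nonextendable set of complex local systems on $X$ of bounded rank. There is an admissible real variation of mixed Hodge structures $U$ on $X$ such that the fibers of the period map $\phi_U\colon\tilde X^U\to D$ have compact connected components, and the Stein factorization of $\phi_U$ descends to the coarse $\Sigma$-Shafarevich morphism of $X$.
\end{thm}

Here $\tilde X^U$ is the smallest cover trivializing $U$, and ``coarse'' means that we pass to the coarse space of the target, which in \cite{BBT} is a Deligne--Mumford stack. Nonextendability \cite[\S9.1]{BBT} is equivalent to the properness of the Shafarevich morphism and is automatic for projective $X$. Mixed variations cannot be avoided, as every polarizable pure variation on an abelian variety has constant period map.

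Theorem \ref{main baby} is a consequence of a local statement which needs no hypothesis on $\Sigma$. Let $g\colon Z\to X$ be a morphism from a smooth variety. We say $\Sigma$ is \emph{isotrivial} on $Z$ if for each $r$ there is a finite \'etale cover of $Z$ trivializing $g^*V$ for all $V\in\Sigma$ of rank at most $r$. For a subvariety of $X$ we apply this definition to its regular locus.

\begin{thm}\label{main result}
Let $X$ be a smooth quasiprojective variety and $\Sigma$ any set of complex local systems on $X$. There is an admissible real variation of mixed Hodge structures $U$ on $X$ such that, for every connected locally closed complex submanifold $L\subset X^\an$, the following are equivalent:
\begin{enumerate}
\item The period map of $U$ is constant along $L$.
\item $\Sigma$ is isotrivial on the Zariski closure of $L$.
\end{enumerate}
\end{thm}

In particular the irreducible components of the fibers of this period map cover algebraic subvarieties. One may take $\Sigma$ to be the set of all local systems of all ranks, so a single period map detects every linear representation of $\pi_1(X)$.

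A local system is \emph{large} (resp. \emph{generically large}) if it has infinite monodromy on the regular locus of every positive-dimensional subvariety (resp. of every such subvariety through a very general point).

\begin{cor}\label{cor large}
A smooth quasiprojective variety has a large (resp. generically large) complex local system if and only if it has an admissible real variation of mixed Hodge structures whose period map has discrete fibers (resp. is generically immersive).
\end{cor}

For projective varieties this topological condition therefore has a purely algebraic formulation.

\begin{cor}\label{cor Higgs}
A smooth projective variety $X$ has a large (resp. generically large) complex local system if and only if it has a semistable Higgs bundle $(E,\theta)$ with vanishing rational Chern classes such that $\theta$ pulls back nontrivially to every curve (resp. such that $\theta\colon T_X\to\mathcal{E}nd(E)$ is generically injective).
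\end{cor}

We also get a description of the Stein space provided by the linear Shafarevich theorem \cite{EKPR}.

\begin{cor}\label{cor universal}
Let $X$ be a smooth projective variety whose fundamental group has a faithful complex linear representation. The Cartan--Remmert reduction of the universal cover of $X$ is the Stein factorization of a period map.
\end{cor}

The closest earlier result we know is that of Brunebarbe--Daniel \cite[Appendix D]{Dan}, who under additional hypotheses describe semisimple Shafarevich morphisms by the infinite-dimensional period maps of harmonic bundles.

We point out two limitations. The variation $U$ is only defined over $\mathbb{R}$, and we do not show that it can be chosen integral or with discrete monodromy. Moreover $X$ is assumed smooth because we use $\ell$-adic companions, so for a normal variety we obtain $U$ only on a resolution.

The proof of Theorem \ref{main result} uses neither buildings nor the existence of Shafarevich morphisms. It has three ingredients, which we describe next.

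\subsection{Universal variations}
Eyssidieux--Simpson \cite{ES} in the projective case, and Bakker--Brunebarbe--Tsimerman in general, showed that the $k$th order universal deformation of a variation of Hodge structures is a variation of mixed Hodge structures. After enlarging $\Sigma$ to a \emph{saturated} set (Definition \ref{def saturated}), this gives a tower of variations $V_k$. The variation $U$ will be the real variation underlying $V_k\oplus\bar V_k$ for large $k$. By noetherianity, if $U$ is constant along $L$ then so is the entire tower.

\subsection{Zariski dense fibers bound the monodromy}
The main new observation is that this forces the algebraic monodromy groups of the tower to stabilize on the Zariski closure of $L$.

\begin{thm}\label{intro bound}
Let $V$ be an admissible complex variation of mixed Hodge structures on a smooth quasiprojective variety $Z$, with connected algebraic monodromy group $\G$. If $V$ is constant along a Zariski dense connected submanifold of $Z^\an$, then the unipotent radical of $\G$ has dimension at most $2(\dim Z+\dim\G^\ab)$.
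\end{thm}

The proof adapts the approach of Bl\'azquez-Sanz--Casale--Freitag--Nagloo \cite{BCFN} to the Ax--Schanuel theorem. Once the monodromy stabilizes, the semisimplified restrictions of our local systems can vary only through twists by characters. Such twists would produce a nonconstant map to a semiabelian variety which is constant on $L$, so only finitely many semisimplifications occur. This replaces the integrability theorem for the Katzarkov--Zuo foliation in \cite{Eys,BBT}.

\subsection{Integrality along a subvariety}
The finitely many remaining local systems are handled by the following.

\begin{thm}\label{intro integral}
Let $g\colon Z\to X$ be a morphism of smooth quasiprojective varieties and $\cS$ a saturated set of local systems on $X$. Suppose the set $\cW$ of isomorphism classes of simple subquotients of the $g^*V$, $V\in\cS$, is finite. Then the traces of the monodromy of every $W\in\cW$ are algebraic integers.
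\end{thm}

Neither the members of $\cS$ nor those of $\cW$ are assumed to be rigid. The proof combines the counting argument of Esnault--Groechenig \cite{EG} with the construction of arithmetic local systems due to Drinfeld \cite{Dri01} and de Jong--Esnault \cite{dJE}.

\subsection{Outline}
In Section \ref{sect:universal} we define saturated sets and recall their universal variations. In Section \ref{sect:dense} we study variations which are constant along a Zariski dense submanifold and prove Theorem \ref{intro bound}. In Section \ref{sect:integral} we prove Theorem \ref{intro integral}. In Section \ref{sect:proofs} we deduce the main results.

\subsection{Notation}
Varieties are irreducible, quasiprojective, and defined over $\bC$ unless stated otherwise. Submanifolds are complex, connected, and locally closed. We mostly suppress basepoints. The \emph{algebraic monodromy group} of a local system is the Zariski closure of its monodromy group. We often use that the image of $\pi_1$ under a dominant morphism of smooth varieties has finite index.

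\section{Saturated sets and their universal variations}\label{sect:universal}

\subsection{Variations of mixed Hodge structures}
By a \emph{variation} on a smooth variety $Z$ we mean an admissible graded-polarizable complex variation of mixed Hodge structures $(V,W,F,F')$ in the sense of \cite[\S4.2]{BBT}. Thus $F$ is holomorphic, $F'$ is antiholomorphic, and the local monodromy is quasiunipotent. The conjugate local system $\bar V$ is a variation with holomorphic filtration $\overline{F'}$, and $V\oplus\bar V$ is the complexification of an admissible real variation. We need the following standard facts; see \cite{SZ,Kas}, \cite[\S1.12--1.13]{Del87}, and \cite[\S4.4]{BBT}.
\begin{enumerate}
\item[(H1)] Variations form a Tannakian category and are stable under pullback. The filtration $F$ is algebraic in the regular singular flat bundle associated to $V$. If the local monodromy is unipotent, $F$ extends to the Deligne extension with $\gr_F\gr^W$ locally free.
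\item[(H2)] The local system $\gr^WV$ is semisimple, and its simple summands underlie pure variations.
\item[(H3)] The groups $H^i(Z,V)$ have functorial mixed Hodge structures, compatible with connecting homomorphisms, and $H^0(Z,V)\otimes\bC_Z\to V$ is a morphism of variations. In particular a variation with trivial monodromy is constant.
\end{enumerate}

We say $V$ is \emph{constant along} a submanifold $L\subset Z^\an$ if $F$ and $F'$ are flat on $L$. Equivalently, the period map of $V\oplus\bar V$ is constant along $L$, or the Higgs field of $\gr_F(V\oplus\bar V)$ vanishes on $TL$. This property passes to direct sums, tensor products, duals, and subquotients.

\subsection{Saturated sets}
We use a variant of the Shafarevich saturation of \cite[\S9.5]{BBT} in which only smooth sources are allowed.

\begin{defn}\label{def saturated}
Let $X$ be a smooth variety and $r\geq1$. A set $\cS$ of local systems on $X$ is \emph{saturated} of level $r$ if there are finitely many morphisms $f_i\colon Y_i\to X$ from smooth varieties such that $\cS$ consists of all $V$ with $\rk V\leq r$ for which every $f_i^*V$ is trivial.
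\end{defn}

Thus $\cS$ is the set of representations of rank at most $r$ of the quotient $\Delta$ of $\pi_1(X)$ by the normal subgroup generated by the images of the $\pi_1(Y_i)$. It is closed under subquotients and under the action of $\Aut(\bC)$ on coefficients. We let
\[R=\Hom(\Delta,\GL_r)_{\mathrm{red}},\]
a reduced affine scheme over $\bC$ with a natural model $R_\bQ$ over $\bQ$. After adding a trivial summand, every member of $\cS$ is a point of $R$.

\begin{lem}\label{lem saturation}
Any set $\Sigma$ of local systems of rank at most $r$ is contained in a saturated set $\cS$ of level $r$ which is isotrivial on the same smooth varieties $Z\to X$ as $\Sigma$.
\end{lem}
\begin{proof}
Let $\cS$ consist of the local systems of rank at most $r$ which are trivial on every smooth variety $Y\to X$ on which all members of $\Sigma$ are trivial. Each $Y$ imposes a closed condition on $\Hom(\pi_1(X),\GL_r)$, so finitely many suffice.
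\end{proof}

For a point $\rho_j\in R(\bC)$, let $(A_j,\fm_j)$ be the completed local ring of $R$ at $\rho_j$. It is reduced. Let $\hat\rho_j\colon\pi_1(X)\to\GL_r(A_j)$ be the universal representation, and let $V_{j,k}$ be the complex local system underlying its reduction modulo $\fm_j^{k+1}$.

\begin{thm}[Bakker--Brunebarbe--Tsimerman]\label{thm BBT}
Let $\cS$ be a saturated set. There are finitely many points $\rho_j\in R(\bC)$, at least one on each irreducible component, such that the $V_{j,0}$ underlie pure variations of weight $0$, all the $V_{j,k}$ underlie variations, and the projections $V_{j,k+1}\to V_{j,k}$ are morphisms of variations.
\end{thm}
\begin{proof}
The stack $[\GL_r\backslash R]$ is the reduction of an intersection of preimages of trivial local systems, so it is a closed absolute Hodge substack of the Betti stack \cite[\S9.4]{BBT}. By \emph{loc.\ cit.}, each of its geometric irreducible components contains a point $\rho_j$ underlying a pure variation with quasiunipotent local monodromy. By \cite[Theorem 4.2]{BBT}, the completed local ring of the full representation space at $\rho_j$ is a pro-mixed Hodge algebra over which the universal local system is a pro-variation. Being a Hodge substack includes the condition that $A_j$ is a quotient pro-mixed Hodge algebra \cite[\S4.10, \S8.5]{BBT}, and the claim follows by base change.
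\end{proof}

We call $V_k=\bigoplus_jV_{j,k}$ the \emph{universal variations} of $\cS$. Since $R$ is reduced and each component contains some $\rho_j$, we have an injection
\begin{equation}\label{eq inject}
\cO(R)\hookrightarrow\prod\nolimits_jA_j.
\end{equation}
Moreover an element of $\pi_1(X)$ which acts trivially on all members of $\cS$ acts trivially on every $V_k$.

\section{Variations with a Zariski dense fiber}\label{sect:dense}

In this section we prove three restrictions on the monodromy in the following situation.

\begin{setup}\label{setup dense}
$Z$ is a smooth variety, $L\subset Z^\an$ is a Zariski dense submanifold, and $V$ is a variation on $Z$ which is constant along $L$. We fix $z\in L$ and let $\G\subset\GL(V_z)$ be the algebraic monodromy group, with Lie algebra $\fg$.
\end{setup}

Every nonempty open subset of $L$ is again Zariski dense. We may therefore shrink $L$ and lift it to any connected finite \'etale cover of $Z$.

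By Chevalley's theorem there is a finite direct sum $T$ of tensor constructions $V^{\otimes a}\otimes(V^\vee)^{\otimes b}$ and a rank one sub-local system $\chi\subset T$ such that $\G$ is the stabilizer of the line $\chi_z$ in $\GL(V_z)$. We fix such $T$ and $\chi$.

\subsection{The unipotent radical}

\begin{proof}[Proof of Theorem \ref{intro bound}]
Assume Setup \ref{setup dense} with $\G$ connected. Let $P\to Z$ be the bundle whose fiber over $y$ consists of the isomorphisms $p\colon V_z\to V_y$ carrying $\chi_z$ to $\chi_y$. By the Riemann--Hilbert correspondence, $P$ is an algebraic principal $\G$-bundle and its connection form $\Omega=p^{-1}\nabla p$ is an algebraic $\fg$-valued one-form. In a local flat trivialization $\Omega$ is the Maurer--Cartan form of $\G$, so
\begin{equation}\label{eq MC}
d\Omega+\tfrac12[\Omega,\Omega]=0.
\end{equation}
After shrinking $L$, let $\hat L\subset P$ be its horizontal lift through the identity of $V_z$, and let $B\subset P$ be the Zariski closure of $\hat L$. It is irreducible and dominates $Z$.

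The condition $p(F_z)=F_y$ is algebraic by (H1) and holds on $\hat L$, hence on $B$. Thus each fiber of $B\to Z$ is contained in an orbit of the stabilizer of $F_z$ in $\G$, and
\begin{equation}\label{eq upper}
\dim B\leq\dim Z+\dim\big(\fg\cap F^0\End V_z\big).
\end{equation}

For a lower bound we argue as in \cite{BCFN}. Let $B^\circ$ be the dense open subset of the regular locus of $B$ on which $\Omega|_B$ has maximal rank, and put $\fh_p=\Omega(T_pB)\subset\fg$ for $p\in B^\circ$. If $v$ is a local vector field on $B^\circ$ with $\Omega(v)=0$, then by \eqref{eq MC} and Cartan's formula the flow of $v$ preserves $\Omega|_B$. Hence the differential of the morphism $p\mapsto\fh_p$, from $B^\circ$ to a Grassmannian, vanishes on the kernel of $\Omega|_B$. The submanifold $\hat L\cap B^\circ$ is connected, tangent to this kernel, and Zariski dense in $B^\circ$. So $\fh_p=\fh$ is independent of $p$, and by \eqref{eq MC} it is a Lie subalgebra.

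Let $H\subset\G(\bC)$ be the connected immersed Lie subgroup with Lie algebra $\fh$. In its tautological trivialization, the pullback of $P$ to $B^\circ$ has an $\fh$-valued connection form. The monodromy of $V$ on $B^\circ$ therefore lies in a conjugate of $H$. As $B^\circ\to Z$ is dominant and $\G$ is connected, $H$ is Zariski dense in $\G$. It follows that $\fh$ is an ideal. Then $H$ acts trivially on $\fg/\fh$, hence so does $\G$, and $[\fg,\fg]\subset\fh$. Since $\dim\fh\leq\dim B$, we obtain from \eqref{eq upper}
\[\dim\fg/(\fg\cap F^0\End V_z)\leq\dim Z+\dim\G^\ab.\]
The same argument for $\bar V$ gives this inequality with $F'$ in place of $F$.

By (H2), the Lie algebra $\fn$ of the unipotent radical of $\G$ lies in $W_{-1}\End V_z$. In a complex mixed Hodge structure $W_{-1}\cap F^0\cap F'^0=0$, so $\fn$ injects into $\fg/(\fg\cap F^0)\oplus\fg/(\fg\cap F'^0)$. This proves the theorem.
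\end{proof}

\subsection{Additive characters}
Let $\T_0$ be the Tannaka group of the category of complex mixed Hodge structures. It acts on $V_z$. The next lemma is the version with complex coefficients of a result of Andr\'e \cite{And} and D'Addezio--Esnault \cite{DE}.

\begin{lem}\label{lem normal}
The group $\T_0$ normalizes $\G$, and the Tannaka group at $z$ of the category generated by $V$ and the constant variations is $\G\rtimes\T_0$.
\end{lem}
\begin{proof}
Call this Tannaka group $\T\subset\GL(V_z)\times\T_0$. It contains $\G=\G\times1$, and the projection $\T\to\T_0$ is split by taking the mixed Hodge structure at $z$.

The local system $\chi$ embeds in $\gr^WT$, so it underlies a variation by (H2). By (H3), the image $I$ of $\chi\otimes H^0(Z,\chi^\vee\otimes T)\to T$ is a subvariation, so $\T$ preserves $I_z$. Now $\G$ is exactly the group of elements of $\GL(V_z)$ which act on $I_z$ by a scalar. Hence $\G$ is normal in $\T$. Representations of $\T/\G$ are variations with trivial monodromy, which are constant by (H3). Thus $\T/\G=\T_0$.
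\end{proof}

We regard $\Hom(\G,\G_a)$ as a subspace of $\Hom(\pi_1(Z),\bC)=H^1(Z,\bC)$. By the lemma, $\T_0$ acts on it.

\begin{prop}\label{prop additive}
Assume Setup \ref{setup dense}. Let $H\subset\Hom(\G,\G_a)$ be a $\T_0$-stable subspace which is defined over $\bQ$ as a subspace of $H^1(Z,\bC)$. Then $H=0$.
\end{prop}
\begin{proof}
The group $\G\rtimes\T_0$ acts on the variety $\G$ by translation and conjugation, and preserves the space of functions $\bC\oplus H$. By Lemma \ref{lem normal} we get an exact sequence of variations
\[0\to\bC_Z\to E\to H\otimes\bC_Z\to0\]
in the category generated by $V$ and the constant variations. In particular $E$ is constant along $L$. Up to sign, the connecting homomorphism $H\to H^1(Z,\bC)$ is the inclusion. By (H3), $H$ is therefore a rational sub-mixed Hodge structure of $H^1(Z)$. Taking a quotient of the Albanese variety of $Z$, we obtain a morphism $a\colon Z\to A$ to a semiabelian variety with $a^*H^1(A,\bC)=H$.

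Since $H$ has weights $1$ and $2$, we have $\bC_Z=W_0E$, and $F^1E\to F^1H\otimes\cO_Z$ is an isomorphism. By (H1) it remains one on the Deligne extensions. Let $\tilde h$ be the section of $F^1E$ lifting $h\in F^1H$. Then $\omega_h=\nabla\tilde h$ takes values in $\bC_Z$. It is a logarithmic one-form on $Z$ with class $\pm h$. As $F^1E$ is flat on $L$ and meets $\bC_Z$ trivially, $\omega_h$ pulls back to zero on $L$.

Logarithmic one-forms are determined by their classes, so the pullbacks under $a$ of the invariant one-forms on $A$ are among the $\omega_h$. Hence $a$ is constant on $L$, and so on $Z$. Thus $H=0$.
\end{proof}

\subsection{Discrete monodromy}

\begin{lem}\label{lem discrete}
Assume Setup \ref{setup dense}. If $V$ is pure and has discrete monodromy, then it has finite monodromy.
\end{lem}
\begin{proof}
We may replace $V$ by the real variation $V\oplus\bar V$, and by Selberg's lemma assume its monodromy group $\Gamma$ is torsion-free. Choose a log smooth projective compactification of $Z$, and let $Z'$ be the complement of the boundary components with nontrivial local monodromy. By a theorem of Griffiths, the period map extends to a proper holomorphic map $Z'^{\an}\to\Gamma\backslash D$; see \cite[\S9]{Gri}, where only the discreteness of $\Gamma$ is needed, and compare \cite[\S3.2]{BBT}. The fiber containing $L$ is compact, hence algebraic, hence all of $Z'$. So the period map is constant, and $\Gamma$ is a discrete subgroup of the compact stabilizer of a point of $D$.
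\end{proof}

\section{Integrality along a subvariety}\label{sect:integral}

\subsection{Recollections on $\ell$-adic local systems}
Let $Y$ be a smooth geometrically connected variety over a finite field of characteristic $p$, and let $\ell$ and $\ell'$ be primes different from $p$. We use the following theorems.
\begin{enumerate}
\item[(A1)] (de Jong's conjecture \cite{dJ}, proved by Gaitsgory \cite{Gai}.) If $\ell$ is odd and $\bF$ is a finite field of characteristic $\ell$, every continuous representation $\pi_1(Y)\to\GL_n(\bF[[t]])$ has finite geometric monodromy.
\item[(A2)] (Deligne \cite[1.3.4, 1.3.14, 3.4.1]{Del80}.) A simple lisse Weil $\bar\bQ_\ell$-sheaf is a constant twist of a lisse \'etale sheaf with finite order determinant. A pure lisse sheaf is geometrically semisimple.
\item[(A3)] (Lafforgue \cite{Laf}, Deligne \cite{Del12}, Drinfeld \cite{Dri12}.) A simple lisse $\bar\bQ_\ell$-sheaf $\cG$ with finite order determinant is pure of weight $0$, and its Frobenius eigenvalues are algebraic numbers which are units away from $p$. For each isomorphism $\sigma\colon\bar\bQ_\ell\to\bar\bQ_{\ell'}$ it has a \emph{companion} $\cG^\sigma$, a lisse $\bar\bQ_{\ell'}$-sheaf whose Frobenius characteristic polynomials are the images under $\sigma$ of those of $\cG$. If $\cG$ is tame, so is $\cG^\sigma$ (see \cite{EG}).
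\end{enumerate}
By twisting, companions exist for every simple lisse sheaf whose Frobenius eigenvalues are algebraic units away from $p$.

\begin{lem}\label{lem invariants}
If $\cG$ is lisse and pure of weight $0$ with companion $\cG^\sigma$, then their spaces of geometric invariants have the same dimension.
\end{lem}
\begin{proof}
Let $d=\dim Y$. By geometric semisimplicity, the dimension in question is that of $H^{2d}_c$. This group is pure of weight $2d$, while $H^i_c$ has weights at most $i$ \cite[3.3.1]{Del80}. So its dimension is the number of inverse poles of weight $2d$ of the $L$-function, counted with multiplicity, and the two $L$-functions correspond under $\sigma$.
\end{proof}

\subsection{Proof of Theorem \ref{intro integral}}
Let $f_i\colon Y_i\to X$, $r$, and $\Delta$ be the data defining $\cS$, and set $N=\#\cW$. Since $\cW$ is finite and stable under $\Aut(\bC)$, the traces of its members lie in a number field $K$.

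For a prime $\ell'$, let $\cW_{\ell'}$ be the set defined like $\cW$ using topological local systems with coefficients in $\bar\bQ_{\ell'}$. Every isomorphism $\bC\cong\bar\bQ_{\ell'}$ identifies $\cW$ with $\cW_{\ell'}$. It therefore suffices to find, for each $\ell'$, $N$ distinct members of $\cW_{\ell'}$ with traces in $\bar\bZ_{\ell'}$. Fix $\ell'$.

\step{1} Choice of residual representations.

Let $\cI$ be the coarse moduli scheme over $\bZ$ of absolutely irreducible representations of $\Delta$ of rank at most $r$. It is of finite type, and its completed local rings at closed points are universal deformation rings (see \cite[\S2]{dJE}). Let $\cI^\circ$ be the locus where $\cI_{\mathrm{red}}$ is smooth over $\bZ$. It is dense in the generic fiber.

The semisimplification of $g^*V$ takes finitely many values, so its character is locally constant in $V\in\cI(\bC)$, with values in $K$. As $\cS$ is closed under subquotients, each $W\in\cW$ occurs in $g^*V$ for some simple $V\in\cS$. Hence there is a connected component $\cI_W$ of $\cI^\circ\otimes\cO_K$ such that $W$ is a subquotient of $g^*V$ for every geometric point $V$ of the generic fiber of $\cI_W$ over $K$.

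Choose a prime $\fl$ of $K$, of odd residue characteristic $\ell$, over which every $\cI_W$ has a closed point, and fix an embedding $K_\fl\subset\bar\bQ_\ell$. Such a point is an absolutely irreducible representation $\bar\rho_W$ of $\Delta$ over a finite field $\bF$, which we may take to be independent of $W$. Let $\Lambda\subset\bar\bZ_\ell$ be the unramified extension of $\cO_{K_\fl}$ with residue field $\bF$, and $D_W$ the universal deformation $\Lambda$-algebra of $\bar\rho_W$. By smoothness,
\[(D_W)_{\mathrm{red}}\cong\Lambda[[t_1,\ldots,t_d]]\]
for some $d$ depending on $W$.

\step{2} Construction of arithmetic local systems.

Spread out $X$, $Z$, and the $Y_i$, together with log smooth projective compactifications and the morphisms $g$ and $f_i$, over a smooth integral scheme of finite type over $\bZ$. Choose a closed point $s$ whose characteristic $p$ does not divide $\ell\ell'\cdot\#\GL_r(\bF)$. For each of these varieties there is a specialization map from the topological fundamental group to the tame fundamental group of the fiber over $\bar s$. These maps have dense image, induce isomorphisms on prime-to-$p$ completions, and are compatible with $g$ and the $f_i$ up to conjugation \cite[XIII]{SGA}.

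The image of any artinian deformation of $\bar\rho_W$ has order prime to $p$. Thus $D_W$ is also the universal ring for those deformations of $\bar\rho_W$, viewed as a tame local system on $X_{\bar s}$, which are trivial on the $Y_{i,\bar s}$. After enlarging the residue field of $s$, the Frobenius $\varphi$ fixes $\bar\rho_W$, and so acts on $D_W$ and on its reduction. Following \cite[Lemmas 2.7 and 2.8]{Dri01}, consider the ring of the fixed locus
\[Q=\Lambda[[t_1,\ldots,t_d]]/(\varphi t_1-t_1,\ldots,\varphi t_d-t_d).\]

We claim $Q/\fl Q$ is artinian. Otherwise there is a local homomorphism $Q\to\bF'[[t]]$ with infinite image, for some finite field $\bF'$. The resulting representation of $\pi_1(X_{\bar s})$ is conjugate to its Frobenius pullback. It therefore extends to the Weil group, and then continuously to $\pi_1(X_s)$ because the target group is profinite. By (A1) it has finite image, so its traces lie in $\bF'$. This is a contradiction, since $D_W$ is topologically generated over $\Lambda$ by traces.

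So $Q$ is finite over $\Lambda$. It has dimension at least one, and hence a $\bar\bZ_\ell$-point. By (A2) this point yields a tame, geometrically simple, lisse $\bar\bQ_\ell$-sheaf $\cV_W$ on $X_s$ with finite order determinant. By construction each $f_i^*\cV_W$ is geometrically trivial, and $W$ is a geometric subquotient of $g^*\cV_W$.

\step{3} Counting companions.

Choose $\sigma\colon\bar\bQ_\ell\cong\bar\bQ_{\ell'}$. The companions $\cV_W^\sigma$ are tame by (A3), and geometrically trivial on the $Y_{i,s}$ by Lemma \ref{lem invariants}. Through the specialization map they define $\bar\bQ_{\ell'}$-representations of $\Delta$ of rank at most $r$.

Enlarge the residue field of $s$ so that the simple subquotients of $\bigoplus_Wg^*\cV_W$ are geometrically simple. They are pure of weight $0$ and have companions. By Chebotarev's theorem, the semisimplifications of these companions are subquotients of $\bigoplus_Wg^*\cV_W^\sigma$. By Step 2 we can choose $N$ of the simple subquotients, say $\cG_1,\ldots,\cG_N$, which are pairwise geometrically nonisomorphic. Applying Lemma \ref{lem invariants} to $\cG_a^\vee\otimes\cG_b$ and using (A2), we find that the $\cG_a^\sigma$ are geometrically simple and pairwise geometrically nonisomorphic.

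The specialization map for $Z$ has dense image, so the $\cG_a^\sigma$ define $N$ distinct members of $\cW_{\ell'}$. They come from continuous representations of a profinite group, so their traces lie in $\bar\bZ_{\ell'}$. \qed

\section{Proof of Theorem \ref{main result} and Theorem \ref{main baby}}\label{sect:proofs}

\subsection{Main step}

\begin{prop}\label{prop main}
Let $\cS$ be a saturated set on a smooth variety $X$, with universal variations $V_k$. Let $g\colon Z\to X$ be a morphism from a smooth variety and $L\subset Z^\an$ a Zariski dense submanifold. If every $g^*V_k$ is constant along $L$, then $\cS$ is isotrivial on $Z$.
\end{prop}
\begin{proof}
Fix $z\in L$ and put $\Gamma=\pi_1(Z,z)$. Let $\G_k\subset\prod_j\GL_r(A_j/\fm_j^{k+1})$ be the algebraic monodromy group of $g^*V_k$. After passing to a finite \'etale cover of $Z$, we may assume $\G_0$ is connected. We will show that $\Gamma$ then acts trivially on every member of $\cS$.

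\step{1} The groups $\G_k$ stabilize.

The group $\G_0$ is reductive by (H2), and the projections $\G_{k+1}\to\G_k$ are surjective with unipotent kernel. So $\G_k$ is connected, and its unipotent radical is the kernel of $\G_k\to\G_0$. The group $\G_k^\ab$ is the product of a torus quotient of $\G_0$ and a vector group in which $H_1(Z,\bZ)$ has Zariski dense image. Theorem \ref{intro bound} therefore gives
\[\dim\G_k\leq\dim\G_0+2\big(\dim Z+\dim\G_0+b_1(Z)\big)\]
for all $k$. Hence $\G_{k+1}\to\G_k$ is an isomorphism for $k\gg0$.

Let $\G$ be the stable group and $\G=\N\rtimes\M$ a Levi decomposition, with $\N$ unipotent and $\M\cong\G_0$. Write $\fg$ and $\fn$ for the Lie algebras of $\G$ and $\N$. Each $\hat\rho_j|_\Gamma$ extends to a homomorphism $\G(\bC)\to\GL_r(A_j)$ which is algebraic modulo every power of $\fm_j$. Its derivative $d\hat\rho_j\colon\fg\to\mathfrak{gl}_r(A_j)$ maps $\fn$ into $\fm_j\mathfrak{gl}_r(A_j)$, and $\hat\rho_j(\exp\xi)=\exp(d\hat\rho_j(\xi))$ for $\xi\in\fn$, where the series converges $\fm_j$-adically.

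By complete reducibility, $A_j^r\to\bC^r$ has an $\M$-equivariant $\bC$-linear section. After a change of basis, we may therefore assume that $\M$ acts on $A_j^r=\bC^r\otimes A_j$ through its action on $\bC^r$.

\step{2} The semisimplification of $\hat\rho_j|_\Gamma$ is a sum of twists of constant representations.

Let $\fp$ be a minimal prime of $A_j$. Choose a finite extension $K$ of the fraction field of $A_j/\fp$ such that the $\fg\otimes K$-module $K^r$ has a composition series with absolutely simple factors. Let $B$ be the normalization of $A_j/\fp$ in $K$. It is a complete local domain with residue field $\bC$, finite over $A_j/\fp$.

Consider one composition factor. By Lie's theorem the solvable ideal $\fn$ acts on it by scalars, say through the $\bC$-linear map $\lambda\colon\fn\to K$. Each $\lambda(\xi)$ is an eigenvalue of a matrix with entries in $\fm_B$, so lies in $\fm_B$. The factor is then simple under $\M$, and so has the form $W\otimes K$ for a simple $\M$-summand $W$ of $\bC^r$. Taking traces shows that $\lambda$ kills $[\fg,\fn]$. So $\lambda$ integrates to an element of $\Hom(\G,\G_a)\otimes\fm_B$, trivial on $\M$, which we also denote by $\lambda$.

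The terms of the composition series meet $B^r$ in closed submodules, so they are preserved by the exponential series. They are thus stable under $\G(\bC)$, and $\gamma\in\Gamma$ acts on our factor by
\begin{equation}\label{eq twist}
e^{\lambda(\gamma)}\,W(\gamma).
\end{equation}

\step{3} The smallest subspace $H_\lambda\subset\Hom(\G,\G_a)$ with $\lambda\in H_\lambda\otimes\fm_B$ is defined over $\bQ$ in $H^1(Z,\bC)$.

The space $H_\lambda$ is the annihilator of the kernel of $\lambda\colon H_1(Z,\bC)\to\fm_B$. So it suffices to show that if $y_a=\lambda(\gamma_a)$, for $\gamma_1,\ldots,\gamma_b\in\Gamma$, are linearly independent over $\bQ$, then they are linearly independent over $\bC$.

Let $R'$ be the irreducible component of $R$ determined by $\fp$, and $x_1,\ldots,x_d$ a system of parameters of its local ring at $\rho_j$. Then $B$ is a finite extension of $\bC[[x_1,\ldots,x_d]]$, and the function field of $R'$ is algebraic over $\bC(x_1,\ldots,x_d)$. The derivations $\partial_i=\partial/\partial x_i$ extend to $K$, with field of constants $\bC$. A nonzero multiple of each preserves $B$ and is therefore continuous. Hence $u_a=e^{y_a}$ satisfies $\partial_iu_a=u_a\partial_iy_a$.

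By \eqref{eq twist}, a nonzero complex multiple of $u_a$ is an eigenvalue of $\gamma_a$ in the universal representation over $R'$. So $u_a$ is algebraic over $\bC(x_1,\ldots,x_d)$, and the Jacobian criterion gives
\[\trdeg_\bC\bC(u_1,\ldots,u_b)=\rk(\partial_iu_a)=\rk(\partial_iy_a).\]
The $y_a$ lie in $\fm_B$, so they are $\bQ$-linearly independent modulo $\bC$. Ax's theorem \cite[Theorem 3]{Ax} then states that
\[\trdeg_\bC\bC(y_1,\ldots,y_b,u_1,\ldots,u_b)\geq b+\rk(\partial_iy_a).\]
Thus the $y_a$ are even algebraically independent over $\bC$.

\step{4} For every $\rho\in R(\bC)$, the semisimplification of $\rho|_\Gamma$ is one of the $\rho_j|_\Gamma$.

Let $H$ be the sum of the $H_\lambda$ over all $j$, all $\fp$, and all composition factors. It is defined over $\bQ$ by Step 3. An element $\xi\in\fn$ is killed by $H$ if and only if $d\hat\rho_j(\xi)$ is nilpotent modulo every minimal prime of every $A_j$. As the $A_j$ are reduced, the annihilator of $H$ in $\fn$ is
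\[\fn_0=\{\xi\in\fn\mid\xi^r=0\text{ in }\End(g^*V_k)_z\text{ for all }k\}.\]
Since $\Hom(\G,\G_a)$ injects into $\fn^\vee$, the space $H$ is in turn the annihilator of $\fn_0$ in $\Hom(\G,\G_a)$.

The group $\T_0$ acts on the fibers $(g^*V_k)_z$ compatibly with the projections, and normalizes each $\G_k$ by Lemma \ref{lem normal}. It therefore preserves $\fn_0$, and hence $H$. Proposition \ref{prop additive}, applied to $g^*V_k$ for $k\gg0$, shows that $H=0$.

Thus every $\lambda$ vanishes. By \eqref{eq twist}, $\tr\hat\rho_j(\gamma)=\tr\rho_j(\gamma)$ in $A_j$ for all $\gamma\in\Gamma$. So the function $\rho\mapsto\tr\rho(\gamma)$ is constant on each component of $R$ through $\rho_j$, and the claim follows.

\step{5} The group $\G_0$ is trivial.

By Step 4, the set $\cW$ of simple subquotients of the $g^*V$ with $V\in\cS$ is the set of simple summands of $g^*V_0$. It is finite and stable under $\Aut(\bC)$. By Theorem \ref{intro integral}, the character $\tau$ of $\bigoplus_{W\in\cW}W$ therefore takes values in $\bZ$.

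The image of $\Gamma$ spans the algebra $\prod_{W\in\cW}\End(W)$, on which $\tau(ab)$ is a nondegenerate bilinear form. If $\gamma_1,\ldots,\gamma_m\in\Gamma$ map to a basis, then $a\mapsto(\tau(a\gamma_i))_i$ is a linear isomorphism onto $\bC^m$ taking the image of $\Gamma$ into $\bZ^m$. This algebra acts faithfully on $(g^*V_0)_z$, so $g^*V_0$ has discrete monodromy. By Lemma \ref{lem discrete} the monodromy is finite, and the connected group $\G_0$ is trivial.

\step{6} End of proof.

Now $\G$ is unipotent, and by Step 4 so is the action of $\Gamma$ on every $\rho\in R(\bC)$. As $R$ is reduced, the $r$th power of the augmentation ideal of $\bQ[\Gamma]$ maps to zero in the matrix algebra $\mathrm{Mat}_r(\cO(R_\bQ))$. The image $\mathcal{A}$ of $\bQ[\Gamma]$ is thus a finite-dimensional $\bQ$-algebra. By \eqref{eq inject}, $\mathcal{A}\otimes\bC$ injects into $\End(g^*V_k)_z$ for $k\gg0$.

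Hence $\G$ is the Zariski closure of the image of $\Gamma$ in $\mathcal{A}\otimes\bC$. It is defined over $\bQ$, and $\Gamma$ maps to $\G(\bQ)$. So all of $\Hom(\G,\G_a)$ is defined over $\bQ$ in $H^1(Z,\bC)$, and it vanishes by Proposition \ref{prop additive}. A unipotent group with no nonzero additive character is trivial. Therefore $\Gamma$ has trivial image in $\mathcal{A}$, and acts trivially on every member of $\cS$.
\end{proof}

\subsection{Proof of Theorem \ref{main result}}\label{subsect main}
For each $r$, let $\cS_r$ be the saturated set associated by Lemma \ref{lem saturation} to the members of $\Sigma$ of rank at most $r$. Let $V^{(r)}_k$ be its universal variations, and $U_{r,k}$ the real variation with complexification $V^{(r)}_k\oplus\bar V^{(r)}_k$. If $\Sigma$ has bounded rank we use only one value of $r$, larger than all the ranks.

By (H1), the tangent vectors killed by the Higgs field of $U_{r,k}$ form a Zariski closed subset $C_{r,k}$ of the total space of $TX$. By noetherianity there is a finite set $J$ of pairs $(r,k)$ for which $\bigcap_JC_{r,k}$ is the intersection of all the $C_{r,k}$. Put $U=\bigoplus_JU_{r,k}$.

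Let $L\subset X^\an$ be a submanifold and $Z$ the regular locus of its Zariski closure. Then $L\cap Z$ is connected, dense in $L$, and Zariski dense in $Z$.

If $U$ is constant along $L$, then $TL$ is contained in every $C_{r,k}$, so every $V^{(r)}_k$ is constant along $L$. By Proposition \ref{prop main} each $\cS_r$ is isotrivial on $Z$, and hence so is $\Sigma$.

Conversely, if $\Sigma$ is isotrivial on $Z$, then so is each $\cS_r$. Then $U$ has finite monodromy on $Z$. By (H3) it is constant along $Z$, and by continuity along $L$. \qed

\subsection{Proof of Theorem \ref{main baby}}\label{subsect baby}
Let $\cS\supset\Sigma$ and $U$ be as in \S\ref{subsect main}. The set $\cS$ is nonextendable because $\Sigma$ is. By \cite[Theorem 1.3]{BBT}, there is a proper morphism from $X$ to a normal Deligne--Mumford stack from which $\cS$ is pulled back. The induced map $s\colon X\to Y$ to the coarse space is surjective with connected fibers, and contracts exactly the subvarieties on which $\cS$ is isotrivial. By Lemma \ref{lem saturation} these are the subvarieties on which $\Sigma$ is isotrivial, so $s$ is also the coarse $\Sigma$-Shafarevich morphism.

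On a fiber $s^{-1}(y)$, the monodromy of all members of $\cS$ factors through the finite inertia group at $y$. Hence $U$ has finite monodromy there, and the connected components of the preimage of $s^{-1}(y)$ in $\tilde X^U$ are compact. By Theorem \ref{main result}, $\phi_U$ is constant on each of their irreducible components, and so on each connected component.

Conversely, let $C$ be an irreducible component of a fiber of $\phi_U$. A small ball in the regular locus of $C$ maps isomorphically to a submanifold of $X^\an$, whose Zariski closure is contracted by $s$ by Theorem \ref{main result}. So $C$ maps to a point of $Y$.

Thus the fibers of $\phi_U$ and of $\tilde X^U\to Y^\an$ have the same connected components, and these are compact. The quotient of the Stein factorization of $\phi_U$ by the monodromy group is then a proper surjection from $X^\an$ to a normal space with the same fibers as $s$, so it is $s^\an$. \qed

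\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor large}]
If $V$ is large, apply Theorem \ref{main result} to $\Sigma=\{V\}$. The period map of $U$ is not constant along any positive-dimensional submanifold, so it has discrete fibers. If $V$ is generically large, the same holds for submanifolds through a very general point, so the period map is generically immersive.

Conversely, by (H3) the period map of a variation is constant along any subvariety on which the monodromy is finite. So a variation as in the statement is itself large (resp. generically large).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor Higgs}]
Given $U$ as in Corollary \ref{cor large}, take $(E,\theta)=\gr_FU$. It is an iterated extension of the Higgs bundles of polarizable pure variations, hence semistable with vanishing rational Chern classes. Its Higgs field has the same kernel as the differential of the period map.

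Conversely, $(E,\theta)$ corresponds to a local system $V$ under Simpson's equivalence \cite[Corollary 3.10]{Sim}, which commutes with pullback. If $V$ has finite monodromy on the regular locus of a subvariety $Z$, then $(E,\theta)$ pulls back to a trivial Higgs bundle on a smooth projective variety surjecting onto $Z$. So $\theta$ vanishes on the tangent spaces of the regular locus of $Z$. By hypothesis, this is impossible if $Z$ has positive dimension (resp. has positive dimension and meets the open set where $\theta$ is injective).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor universal}]
Let $\Sigma$ consist of a faithful representation. The fundamental groups of the fibers of $s$ have finite image in $\pi_1(X)$, so the argument of \S\ref{subsect baby} applies to the period map of $U$ on the universal cover $\tilde X$. Every irreducible compact analytic subset of $\tilde X$ maps onto a subvariety on which $\Sigma$ is isotrivial. The connected components of the fibers of the period map are therefore the maximal connected compact analytic subsets of $\tilde X$, which are the fibers of the Cartan--Remmert reduction.
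\end{proof}

\end{document}
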